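\documentclass[11pt,a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{prop}{Proposition}[section]
\newtheorem{corol}[prop]{Corollary}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{subl}[prop]{Sublemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}\newcommand{\Z}{\mathbb{Z}}\newcommand{\T}{\mathbb{T}}
\newcommand{\E}{\mathbb{E}}\renewcommand{\P}{\mathbb{P}}
\newcommand{\cA}{\mathcal{A}}\newcommand{\cB}{\mathcal{B}}\newcommand{\cH}{\mathcal{H}}
\newcommand{\cO}{\mathcal{O}}\newcommand{\cS}{\mathcal{S}}\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\diam}{diam}\DeclareMathOperator{\sign}{sign}

\begin{document}

\title{Ergodicity and Unbounded Motion for Generic Outer Billiards of Class $C^2$}
\author{Claude}
\date{Autonomous unpublished manuscript}

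\begin{abstract}
We consider outer billiards around convex plane curves of class $C^2$ with positive curvature. For a residual set of such curves, the outer billiard map is conservative and ergodic with respect to area on the whole exterior of the table. Consequently almost every orbit goes arbitrarily far from the table and comes back arbitrarily close to it. This answers the Moser--Neumann question in class $C^2$, for almost every initial point.
\end{abstract}

\maketitle

\section{Introduction}

Let $x$ be a point outside a convex plane table. Choose, consistently with an orientation, one of the two tangent lines through $x$, and reflect $x$ in the point of tangency. This is the \emph{outer billiard map}. It preserves area, and its phase space has infinite measure. Moser \cite{M2} proposed it as a model for the stability problem of celestial mechanics and asked, as Neumann had, whether its orbits must be bounded.

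The answer depends on the regularity of the table. If the boundary is smooth enough and positively curved, KAM theory provides invariant curves arbitrarily far away \cite{M1,D}, so every orbit is bounded. The same is true, for different reasons, of a large class of polygons \cite{GS}. Unbounded orbits were found by Schwartz \cite{S} for a kite, and by Dolgopyat and Fayad \cite{DF} for the half-disc. Both tables have corners. Boyland \cite{Bo} showed that a vanishing or discontinuous radius of curvature destroys the invariant curves near the table, and Genin \cite{G} constructed an outer billiard with a hyperbolic region.

Here we treat tables with continuous positive curvature, where none of these sources of instability is present. We show that the typical one is nevertheless ergodic.

\subsection{The Generic Outer Billiard}

An \emph{oval} is a closed convex curve of class $C^2$ with positive curvature. We identify it with its support function. The ovals then form the open subset
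$$
\cO=\{h\in C^2(\T);\ h+h''>0\}
$$
of $C^2(\T)$, where $\T=\R/2\pi\Z$. Let $T_h$ be the outer billiard map and let $m$ be area.

\begin{thm}\label{t.main}
There is a residual subset of $\cO$ whose elements $h$ have the following property: $T_h$ is conservative and ergodic with respect to $m$ on the whole exterior of the oval.
\end{thm}

\begin{corol}
For a generic oval, almost every forward orbit is dense in the exterior. In particular it is unbounded, it is recurrent, and it accumulates on the table.
\end{corol}

There are such ovals arbitrarily $C^2$-close to the circle, whose outer billiard is integrable. By \cite{M1,D}, no sufficiently smooth oval is among them.

\subsection{Other Results on Generic Ergodicity}

Ergodicity is generic for conservative homeomorphisms \cite{OU}. For ordinary convex billiards it is generic in the $C^1$ topology, by approximation with polygons; see \cite{Tr}. That method does not reach ovals, since polygons do not approximate them in $C^2$. The strictly convex ergodic billiards of \cite{FH} also have corners.

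The closest earlier work is the recent theorem of Tang and Li \cite{TL}: ergodicity is $C^1$-generic for volume-preserving diffeomorphisms of closed manifolds. We take several ideas from their proof:
\begin{itemize}
\item independent random perturbations at many scales, the smallest of which acts as noise until the first close return;
\item an $L^2$ estimate for the separation of nearby orbits, conditionally on one of them;
\item a second moment bound computed with two noisy orbits.
\end{itemize}
Their perturbations are supported in small balls of the phase space. A perturbation of a table is a function of one variable, and it affects a whole strip. So at scale $r$ we have $r^{-1}$ parameters instead of $r^{-2}$. Moreover, the orbits that meet the same parameter twice fill neighborhoods of curves, which could separate the phase space. The infinite measure is a third difficulty.

\subsection{Main Ideas of the Proof of Theorem~\ref{t.main}}

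Norms of ergodic averages give upper semicontinuous functions of the dynamics, as in the proof of \cite[Theorem~B]{AB}. If the theorem fails, it follows that all ovals in some open set have a bounded invariant function which is uniformly far from constant. We choose a random oval in this set.

An adiabatic invariant at infinity shows that in a long time $N$ orbits explore an area much smaller than $N$. From this we deduce that the invariant function survives the addition of a very small noise.

We then average it over the fine scales of the perturbation, and obtain an almost invariant function whose level curves are not too long. The lack of parameters is compensated by using cancellations at two consecutive tangencies.

Finally, we show that such level curves would produce arcs that stay short for a long time, in the future and in the past. The future and the past each determine the arc up to a small area, and a random kick between them makes the two requirements incompatible.

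\subsection{Questions}

Are there ergodic ovals of class $C^{2+\alpha}$ for some $\alpha>0$? Our recurrence estimates use that a $C^2$-small perturbation at scale $s$ can displace points by a distance comparable to $s$. We also do not know how fast typical orbits move away from the table.

\subsection{Organization of the Paper}

Section~\ref{s.geom} contains the facts about outer billiards that we need. Section~\ref{s.random} introduces the random ovals and estimates recurrence and separation of their orbits. The almost invariant function is constructed in Section~\ref{s.function}, and Section~\ref{s.barrier} shows that it is nearly constant. Theorem~\ref{t.main} is deduced in Section~\ref{s.proof}.

\section{Geometric Preliminaries}\label{s.geom}

\subsection{Coordinates}

Let $\nu(\theta)=(\cos\theta,\sin\theta)$. The oval $h$ is parametrized by $P=h\nu+h'\nu'$. For each exterior point $x$ there are unique $\theta\in\T$ and $t>0$ such that
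$$
x=P(\theta)-t\nu'(\theta),\qquad T_hx=P(\theta)+t\nu'(\theta).
$$
In these coordinates $dm=t\,dt\,d\theta$. We call $\theta$ the \emph{direction} of the step $x\mapsto T_hx$, and write $\theta=\theta^+(x)=\theta^-(T_hx)$. The step is \emph{$\kappa$-regular} if $\kappa\le t\le 1/\kappa$. Extended by the identity on the table, $T_h$ is an area-preserving homeomorphism of $\R^2$. Its inverse is the outer billiard with the opposite orientation, so all our estimates also hold with time reversed.

Fix a $C^\infty$ oval $h_0$. Until Section~\ref{s.proof}, all ovals belong to a small $C^2$ ball around $h_0$, and $K$ denotes a compact subset of their common exterior. The constants $c$, $C$, and those implicit in $O(\cdot)$, $\lesssim$, $\asymp$, may depend on this ball and on $K$.

Differentiating the equation $x\cdot\nu(\theta)=h(\theta)$ gives the following facts for $\kappa$-regular steps.
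\begin{itemize}
\item[(G1)] The step from $x$ depends only on $h$ near $\theta^+(x)$.
\item[(G2)] We have $c\kappa\le\theta^+-\theta^-\le\pi-c\kappa$. The maps $T_h$ and $x\mapsto(\theta^-,\theta^+)$ are locally bi-Lipschitz, and $\theta^\pm$ are $C^2$, all with bounds $C\kappa^{-C}$.
\item[(G3)] Along the family $h+\lambda g$,
$$
\partial_\lambda\theta^+(x)=-g(\theta)/t,\qquad
\partial_\lambda Tx=2g'(\theta)\nu'(\theta)+O(|g(\theta)|/\kappa).
$$
If $g(\theta)=0$, the direction of the step does not change at all.
\item[(G4)] The derivative of $\theta^+$ along $\nu'(\theta^-)$ is $\sin(\theta^+-\theta^-)/t\in[c\kappa^2,C]$.
\end{itemize}

\subsection{Confinement}

\begin{lemma}\label{l.kam}
For each $K$ there is a compact exterior set $K'$ such that the following holds for small $\delta$. If $x_0\in K$, $x_{i+1}=T_{h_i}x_i$ and $\|h_i-h_0\|_{C^1}\le\delta$, then $x_i\in K'$ for $|i|\le\delta^{-1/3}$.
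\end{lemma}

\begin{proof}
The map $T_{h_0}$ has smooth invariant curves surrounding the table, both arbitrarily close to it and arbitrarily far from it, on which it is smoothly conjugate to a rotation \cite{M1,D}; see also \cite{Bo}. Take two that enclose $K$ between them. Near each one choose area-preserving coordinates $(\alpha,y)$ in which the curve is $\{y=0\}$ and is rotated rigidly. One step changes $y$ by $O(y^2+\delta)$. So at least $c\delta^{-1/2}$ steps are needed to cross the band $|y|\le\sqrt\delta$.
\end{proof}

Let $b(\theta)=h(\theta)+h(\theta+\pi)$ be the width, and put $I(x)=t\,b(\theta)$. For large $|x|$, the function $I$ is comparable to $|x|$, and both $I$ and $T_h$ have bounded derivatives.

\begin{lemma}\label{l.infinity}
For large $|x|$, we have $|I(T_h^2x)-I(x)|\lesssim\|h\|_{C^3}|x|^{-2}$.
\end{lemma}

\begin{proof}
Let $f=h+h''$ and $M=\|h\|_{C^3}$. Index successive steps by $0,1,2$, and put $\delta=\pi-(\theta_1-\theta_0)\asymp1/|x|$. Project the identity $t_0\nu'_0+t_1\nu'_1=\int_{\theta_0}^{\theta_1}f\nu'$ on $\nu_1$ and on $\nu_0$, and compare with the integrals over half-circles:
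$$
t_0\sin\delta=b_1-\tfrac12f_0\delta^2+O(M\delta^3),\qquad
t_1\sin\delta=b_0-\tfrac12f_1\delta^2+O(M\delta^3).
$$
Hence $I_1-I_0=\frac\delta2(b_0f_0-b_1f_1)+O(M\delta^2)$. At the next step $\delta$ changes by $O(\delta^2)$, and $\theta_2=\theta_0+O(\delta)$ in $\T$. So the two main terms cancel up to $O(M\delta^2)$.
\end{proof}

\section{Random Ovals}\label{s.random}

\subsection{Definition}

Call the numbers $2\pi/2^k$ \emph{dyadic}, and write $s\approx y$ if $s$ is the largest dyadic number not exceeding $y$. For a large integer $\ell$, let $a=\ell^{-6}$ and
$$
s_0\approx2^{-\sqrt\ell},\quad \rho\approx2^{-\ell^{0.95}},\quad r\approx2^{-\ell},\quad r_1\approx\ell^{-10}r,\quad v\approx2^{-\ell^3}.
$$
\emph{The letter $\Lambda$ stands for any quantity of the form $2^{O(\ell^{0.85})}$.} We omit integer parts.

Fix a cutoff function $\chi$ of Gevrey class $2$, equal to $1$ on $[-1,1]$ and supported in $[-2,2]$. A \emph{layer} of dyadic scale $s$ is a random function
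$$
u_s(\theta)=s^2\sum_{c\in s\Z/2\pi\Z}\chi(y)\big(a\xi_{c}+a\xi'_{c}\,y+A_s\zeta_{c}\,y^2\big),\qquad y=\frac{\theta-c}{s}.
$$
The \emph{height} and \emph{slope} coefficients $\xi_c$, $\xi'_c$ are standard Gaussians conditioned to lie in $[-\ell^2,\ell^2]$, and the $\zeta_c$ are uniform signs. All coefficients are independent. We take $A_s=a$, except that $A_\rho$ is a small positive constant independent of $\ell$.

Let $W=\ell^5$ and $\omega(y)=\chi(5y)\sin(Wy)$. The \emph{ripple} is
$$
u_*(\theta)=ar_1^2W^{-2}\sum_{c\in r_1\Z/2\pi\Z}\pm\,\omega\Big(\frac{\theta-c}{r_1}\Big),
$$
again with independent uniform signs. Write $u_*'=\mu q$, where $\mu=ar_1/W$. Then $|q|\lesssim1$, and $q^2$ is a non-random $r_1$-periodic function with mean $\bar q\asymp1$. The Fourier transform of $\omega$ is $O(e^{-c\sqrt W})$ on $[-1,1]$. Hence, if $\lambda\asymp ar$, averaging over a Gaussian coefficient $\xi$ gives
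\begin{equation}\label{e.smoothing}
\E_\xi\, q(\theta+\lambda\xi)=O(r^{10}),\qquad \E_\xi\, q^2(\theta+\lambda\xi)=\bar q+O(r^{10}).
\end{equation}

Let $\cS$ be the set of dyadic numbers in $(v,r^{12}]\cup[r^2,s_0]$, and let
$$
u=u_*+\sum_{s\in\cS}u_s .
$$
A \emph{seed} $\eta$ is an independent layer of scale $v$. We always have $\|u+\eta\|_{C^2}\lesssim A_\rho+1/\ell$ and $\|u+\eta\|_{C^1}\lesssim s_0$. So $h_0+u+\eta$ lies in the prescribed ball, and Lemma~\ref{l.kam} applies. We abbreviate $T_{h_0+u}$ to $T_u$.

A \emph{path} is a sequence $x_{i+1}=T_{u+\eta_i}x_i$, and $\theta_i$ denotes the direction of the step from $x_i$. A \emph{$\delta$-return} is a pair $i<j$ with $|\theta_i-\theta_j|\le\delta$. In this section the seeds $\eta_i$ are arbitrary and fixed, and they may be zero.

Let $\P$ be the product of area, for the initial point, with the law of the random coefficients, and let $\E$ be the corresponding integral. Since area is preserved, any $x_i$ can serve as the initial point. The $\kappa$-regular paths have total mass $O(\kappa^{-2})$.

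Two small errors will be ignored. First, some Gaussian coefficient exceeds $\ell^2-1$ in modulus with probability less than $2^{-\ell^4/2}$, and this error is never multiplied by more than $2^{O(\ell^3)}$. Second, the modifications of $u$ made below change the lengths $t$ of the steps that we keep track of by $O(s_0\kappa)$. We never chain more than $O(\ell)$ of them, so regularity is kept up to a factor $2$.

\subsection{Changing One or Two Kicks}

Let $d_0=s_0\kappa^{C_0}$, with $C_0$ a large constant. We consider radii $50v\le d\le d_0$, and assume that either $d\ge r^{3/2}$ or $\kappa\le r$. The largest $s\in\cS$ with $s\le d/10$ then satisfies $s\gtrsim\kappa^Cd$.

Let $c$ be the center of that layer nearest to $\theta_k$. A \emph{tilt of radius $d$} at step $k$ adds to $u$ the function
$$
\lambda as\,\chi\big((\theta-c)/s\big)(\theta-\theta_k),\qquad |\lambda|\le\ell^{-2}.
$$

\begin{lemma}\label{l.one}
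Let $\cA$ be an event on which the path is $\kappa$-regular and:
\begin{itemize}
\item $\theta_k$ is at distance at least $d$ from the directions of all steps leading from the initial point to $x_k$;
\item $|\theta_{k+1}-\beta|\le\delta$, where $\beta$ is a random direction not affected by the tilts of radius $d$ at step $k$.
\end{itemize}
If all those tilts send $\cA$ into an event $\cB$, then $\P(\cA)\le(\ell/\kappa)^C(\delta/d)\,\P(\cB)$.
\end{lemma}

\begin{proof}
A tilt preserves $x_k$ and $\theta_k$. It sends $(\xi_c,\xi_c')$ to $(\xi_c-\lambda(\theta_k-c)/s,\ \xi_c'+\lambda)$. This map is injective, has Jacobian $1+O(as/\kappa)$ by (G3), and changes the Gaussian density by a bounded factor. By (G3) and (G4), $\theta_{k+1}$ increases with $\lambda$ at a rate at least $c\kappa^2as$. So values of $\lambda$ spaced by $C\delta/(\kappa^2as)$ give disjoint images of $\cA$ in $\cB$.
\end{proof}

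In the next lemma there may be an auxiliary path, driven by the same $u$.

\begin{lemma}\label{l.two}
Let $n\ge k+3$. Let $\cA$ be an event on which the path is $\kappa$-regular up to time $n$ and:
\begin{itemize}
\item $\theta_k$ and $\theta_{k+1}$ are at distance at least $d$ from all other directions of the path up to time $n$, and from those of the auxiliary path;
\item $(\theta_{n-1},\theta_n)\in E$, where $E\subset\T^2$ has area at most $\delta$ and is determined by the steps before $k$ and the auxiliary path.
\end{itemize}
Suppose that $\cB$ contains every sample that is regular up to step $k+1$ and agrees with a sample of $\cA$ in the steps before $k$, and in $\theta_k,\theta_{k+1}$ up to $d/2$. Then $\P(\cA)\le(\ell/\kappa)^C(\delta/d^2)\,\P(\cB)$.
\end{lemma}

\begin{proof}
Split $\cA$ according to the centers $c,c'$ of scale $s$ nearest to $\theta_k,\theta_{k+1}$. Fix all variables except the slope coefficients at $c$ and $c'$, and assume this slice meets the corresponding piece of $\cA$. By (G1), the point $x_k$ and the set $E$ are constant on the slice. The directions $\theta_k$, $\theta_{k+1}$ vary by $o(s)$, so the slice lies in $\cB$.

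By (G3) and (G4), $\theta_{k+1}$ is monotone in the first coefficient. Along its level curves, the second coefficient moves $x_{k+2}$ monotonically in the direction $\nu'(\theta_{k+1})$. So the map from the two coefficients to $x_{k+2}$ is injective. Its Jacobian has modulus $4(as)^2\sin(\theta_{k+1}-\theta_k)+O(a^2s^3\kappa^{-C})$. Thus $x_{k+2}$ has density at most $(\ell/\kappa)^Cd^{-2}$.

On $\cA$ the later steps do not use these two coefficients, so $x_n$ is the image of $x_{k+2}$ under a fixed area-preserving map. By (G2) it must lie in a fixed set of area $O(\kappa^{-C}\delta)$. Now sum over $c,c'$. Each sample of $\cB$ is counted boundedly many times.
\end{proof}

The same Jacobian computation shows that, given $u$ and $x_0\in K$, two independent random seeds give $x_2$ a density at most $v^{-3}$.

\subsection{Returns}

\begin{lemma}\label{l.return}
Let $n\le r^{-18}$. Assume that $\delta\ge r$, or that $\delta\ge v$ and $\kappa\le r$. The paths that are $\kappa$-regular and have a $\delta$-return in $[0,n]$ have measure at most
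$$
\delta H^{C\log(n+1)},\qquad\text{where } H=n\ell/(\kappa s_0).
$$
For fixed $\kappa$ and $\log n=O(\ell^{1/3}\log\ell)$, this is at most $\Lambda\delta$.
\end{lemma}

\begin{proof}
The case $n=1$ follows from (G2). Let $n'=n-1$ if $n\le20$, and $n'=\lceil3n/4\rceil$ otherwise. Suppose the measure for $n'$ is at most $B\delta$ for all $\delta$, where $Bd_0$ exceeds the mass of the regular paths. We prove the bound $H^CB\delta$ for $n$.

Call a pair $i<j$ \emph{short} if $j-i\le n'$. Having a short $d$-return has measure at most $nBd$. By shifting time, it suffices to treat the event that $|\theta_0-\theta_j|\le\delta$ for a given $j\in(n',n]$ and that there is no short $100\delta$-return.

Let $D$ be the minimum of $d_0$ and the distances of the short pairs in $[0,j]$. Split according to $d\approx D$; there are $O(\ell^3)$ values.

Suppose $\theta_{j-1}$ is at distance at least $d$ from $\theta_0,\dots,\theta_{j-2}$. Apply Lemma~\ref{l.one} at step $j-1$ with $\beta=\theta_0$. As $\cB$ take the existence of a short $3d$-return, or mere regularity if $D=d_0$. We get the bound $H^C(\delta/d)Bd$. The same works in reversed time if $\theta_1$ is at distance at least $d$ from $\theta_2,\dots,\theta_j$.

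Otherwise $\theta_{j-1}$ is within $d$ of some $\theta_i$ with $i<n/4$, and $\theta_1$ is within $d$ of some $\theta_i$ with $i>3n/4$. Let $k=\lfloor n/2\rfloor$. Let $D'$ be the minimum of $d_0$ and the distances from $\theta_k,\theta_{k+1}$ to the other directions in $[0,j]$. These pairs are short, so $d'\approx D'$ satisfies $d'\ge d$. Reversing time if necessary, assume that $D'=d_0$ or that the minimum is attained at an index smaller than $k$.

Now $(\theta_{j-1},\theta_j)$ lies in a set of area $O(nd\delta)$ determined by the steps before $k$. Apply Lemma~\ref{l.two}, taking as $\cB$ the existence of a $3d'$-return in $[0,k+1]$, or regularity if $D'=d_0$. We get $H^C(d\delta/d'^2)Bd'\le H^CB\delta$.
\end{proof}

On short time intervals we can impose two returns.

\begin{lemma}\label{l.double}
Fix $\kappa$, and let $n\le\ell$ and $\delta,\delta'\ge r$. Let $i<j$ and $i'<j'$ be pairs in $[0,n]$ with $i+j\ne i'+j'$. The $\kappa$-regular paths with $|\theta_i-\theta_j|\le\delta$ and $|\theta_{i'}-\theta_{j'}|\le\delta'$ have measure at most $\ell^{Cn}\delta\delta'/d_0^2$.
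\end{lemma}

\begin{proof}
We use induction on $n$, regarding a condition with threshold at least $d_0$ as empty. The bound is trivial if both are empty. We may assume that the non-empty conditions involve both $0$ and $n$. Exchanging the pairs and reversing time if needed, we may also assume that the first condition is non-empty with $j=n$, and that the second is empty or has $i'+j'<n$.

Let $\theta_k$ be the nearest to $\theta_{n-1}$ among $\theta_1,\dots,\theta_{n-2}$. Split according to $k$ and to the dyadic size $d$ of this distance, truncated to $[\delta,d_0]$. (Take $d=d_0$ if $n=2$.) The pair $(k,n-1)$ has sum at least $n$. So the induction hypothesis applies to
$$
\cB=\{|\theta_k-\theta_{n-1}|\le2d,\ |\theta_{i'}-\theta_{j'}|\le2\delta'\}.
$$
If $d=\delta$ we are done.

Otherwise take $x_1$ as the initial point and tilt at step $n-1$. This fixes $\theta_1,\dots,\theta_{n-1}$. It moves $\theta_0$ only if $\theta_0$ is in the support of the tilt, and then by $o(|\theta_0-\theta_{n-1}|)$. So it sends our event into $\cB$. It does not move $\theta_i$, which is close to $\theta_n$ and hence far from $\theta_{n-1}$. Lemma~\ref{l.one} gives the bound $\ell^C(\delta/d)\P(\cB)$.
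\end{proof}

\subsection{Separation}

Let $s\in\cS$ satisfy $s\ge r^{3/2}$ and $s':=\ell^{100}s\le d_0$, and let $n\le\ell^{20}$. Let $c_0$ be a small constant. Denote by $S_n(x_0)$ the set of points whose path, with the same $u$ and seeds, is within $c_0s$ of $x_i$ for $0\le i\le n$. Let $\cA_n(\delta)$ be the event that $x_0\in K$, there is no $s'$-return in $[0,n-1]$, and $\theta_n$ is within $\delta$ of one of $\theta_0,\dots,\theta_{n-1}$. The last condition is empty for $\delta=\pi$.

\begin{lemma}\label{l.separation}
For $\delta\ge s'$, we have
$\E\big[\one_{\cA_n(\delta)}\,m(S_n)\big]\lesssim s^2e^{-cA_s^2n}\,\P(\cA_n(2\delta))$.
\end{lemma}

\begin{proof}
Write $A=A_s$. For $i<n$, define the \emph{flip} at step $i$ as follows. Change the sign $\zeta_c$ of scale $s$ nearest to $\theta_i$. Then restore $u(\theta_i)$ and $u'(\theta_i)$ by adjusting the nearest height and slope coefficients of scale $\approx s'/10$.

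The adjustments are $O(\ell^{-90})$ and have Jacobian $1+O(s')$. The flips are commuting involutions. They preserve $x_0,\dots,x_n$ and $\theta_0,\dots,\theta_{n-1}$, and they move $\theta_n$ by $o(s')$. Any composition of them changes $\P$ by a factor at most $2$.

So it suffices to bound the average of $m(S_n)$ over the $2^n$ compositions. Near $\theta_i$, the resulting functions have the form $u^\circ\pm A(\theta-\theta_i)^2$, with $u^\circ$ fixed. Let $T_i^\pm$ be the corresponding maps and let $B_i=B(x_i,c_0s)$. Define
$$
M_i:L^2(B_{i+1})\to L^2(B_i),\qquad M_if=\tfrac12\one_{B_i}\,(f\circ T_i^++f\circ T_i^-).
$$
The average is $\langle1,M_0\cdots M_{n-1}1\rangle$. We will show that $\|M_iM_{i+1}\|\le1-cA^2$.

For $y$ near $x_{i+1}$, let
$$
\tau_i(y)=\frac{\theta^+(y)-\theta_{i+1}}{\theta^-(y)-\theta_i},
$$
where directions are computed with $u^\circ$ and the appropriate seeds. By (G3) and (G4), $\tau_i\circ T_i^+-\tau_i\circ T_i^-\asymp A$ on $B_i$. By (G2) there is a constant $C_1\ge1$ such that
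\begin{equation}\label{e.cover}
|\tau_i(y)|>1\ \Longrightarrow\ |\tau_{i+1}(T^+_{i+1}y)|\le C_1 .
\end{equation}

Suppose $\|f\|=1$ and $\|M_if\|\ge1-\alpha$. By the parallelogram law, for each bounded $\Psi$,
$$
\int(\Psi\circ T_i^\pm)\,(M_if)^2=\int\Psi f^2+O(\sqrt\alpha).
$$
Take $\Psi=\arctan\tau_i$ and subtract the two identities. It follows that $(M_if)^2$ has mass $O(\sqrt\alpha/A)$ on $\{|\tau_i\circ T_i^+|\le C_1\}$. Hence $f^2$ has mass $O(\sqrt\alpha/A)$ on $\{|\tau_i|\le C_1\}$.

If $\|f\|=1$ and $\|M_iM_{i+1}f\|\ge1-\alpha$, then both conclusions apply to $(M_{i+1}f)^2$. By \eqref{e.cover} the two sets involved cover $B_{i+1}$. So $\sqrt\alpha\gtrsim A$.
\end{proof}

\section{An Almost Invariant Function with Small Variation}\label{s.function}

For a smooth compactly supported function $\phi$, let
$$
\Delta(h,\phi)=\inf_{N\ge1}\Big\|\frac1N\sum_{j=0}^{N-1}\phi\circ T_h^j\Big\|_{L^1(m)} .
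$$

\begin{prop}\label{p.function}
Suppose that $\Delta(h,\phi)\ge\delta_0>0$ on our ball of ovals. Then there is a smooth function $z$, depending on $u$, such that $|z|\le1$, $\E\int z\phi\,dm\ge\delta_0-o(1)$, and for each $K$,
$$
\E\int_K|\nabla z|\,dm\le\Lambda,\qquad \E\int_K|z\circ T_u-z|\,dm\le\Lambda r^{1/200}.
$$
\end{prop}

When the integral in space is written out, $\E$ refers to the random coefficients only. In this section the seeds of a path are random and independent.

\subsection{Stability under Noise}

\begin{lemma}\label{l.noise}
There is a function $w$ of $u$ and $x$ such that $|w|\le1$, $\E\int w\phi\,dm\ge\delta_0$, and for each $K$,
\begin{equation}\label{e.noise}
\E\int_K|w\circ T_{u+\eta}-w|\,dm\lesssim r^2 .
\end{equation}
\end{lemma}

\begin{proof}
Write $T=T_{u+\eta}$. Average the sign of $\sum_{j<N}\phi\circ T^j$ over $N$ backward iterates, and take a weak-star limit point in the variables $(u,\eta,x)$ as $N\to\infty$. We obtain $\Phi$ with $|\Phi|\le1$, $\Phi\circ T=\Phi$ and $\E\int\Phi\phi\,dm\ge\delta_0$. Let $w=\E_\eta\Phi$.

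Let $\psi=\one_K\sign(w\circ T-w)$. The left side of \eqref{e.noise} equals
$$
\E\int(\Phi-w)\psi\,dm-\E\int(\Phi-w)\,\psi\circ T^{-1}dm .
$$
We estimate the first term; the second is the same with time reversed. Put $\psi_0=\psi-\E_\eta\psi$ and $N=r^{-18}$. By invariance of $\Phi$, the first term is bounded in modulus by
\begin{equation}\label{e.average}
\E\Big\|\frac1N\sum_{j<N}\psi_0\circ T^j\Big\|_{L^1(m)} .
\end{equation}
Note that $\psi_0(x)$ depends on $\eta$ only through the coefficients centered within $5v$ of $\theta^+(x)$.

The sum of $h_0$, the ripple and the layers of scale at least $r^2$ has $C^3$ norm $O(r^{-2})$. The remaining layers and the seeds have $C^1$ norm $O(r^{12})$. By Lemma~\ref{l.infinity}, two steps far from the table change $I$ by $O(r^{-2}I^{-2}+r^{12})$. So at least $cr^{-19}$ steps are needed to pass between $I=r^{-7}$ and $I=2r^{-7}$. Therefore every orbit or path that visits $K$ before time $N$ starts in a fixed disc of area $O(r^{-14})$.

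Let $\kappa=r^{21}$. Consider the paths that start in this disc, outside the table. Those that fail to be $\kappa$-regular before time $N$ have measure $O(N\kappa)=O(r^3)$. The regular ones with a $20v$-return have measure at most $v2^{O(\ell^2)}$, by Lemma~\ref{l.return}.

Along any other path, different steps use disjoint sets of seed coefficients. By (G1), the law of these paths and of the values of $\psi_0$ along them is the same whether the seeds are independent or all equal. So, up to $O(r^3)$, we may compute \eqref{e.average} with independent seeds. The summands are then martingale differences, each of squared $L^2$ norm $O(m(K))$. The Cauchy--Schwarz inequality on the disc gives the bound $O\big((r^{-14}/N)^{1/2}\big)=O(r^2)$.
\end{proof}

\subsection{Cancellation at Two Consecutive Steps}

Call the layers of scale greater than $r$ \emph{coarse}, and the rest of $u$ \emph{fine}. Let $F$ be the outer billiard map of $h_0$ plus the coarse layers. Let $\tilde\theta_0$, $\tilde\theta_1$ be the directions of the first two steps of the $F$-orbit of $x_0$. They are within $O(r)$ of $\theta_0$, $\theta_1$.

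A \emph{local function} is a function $\psi=O(1)$, vanishing unless $x_0\in K$, which depends only on $x_0$, $\eta_0$, $\eta_1$, the coarse layers, and the fine coefficients centered within $10r$ of $\tilde\theta_0$ or $\tilde\theta_1$. It is \emph{balanced at $\tilde\theta_i$} if its mean over the fine coefficients centered within $10r$ of $\tilde\theta_i$ is $O(r^{10})$.

\begin{lemma}\label{l.balanced}
If a local function $\psi$ is balanced at one of $\tilde\theta_0,\tilde\theta_1$, then $|\E[w(x_0)\psi]|\le\Lambda\sqrt r$. If it is balanced at both, then $|\E[w(x_0)\psi]|\le\Lambda r$.
\end{lemma}

\begin{proof}
Let $L=\ell^{16}$, $n_j=(10L)^j$, $p=\ell^{1/3}$ and $n=n_p$. Extend the path back to time $-n$. It stays in a fixed compact set, by Lemma~\ref{l.kam}. Consider the list
$$
\theta_{-n},\dots,\theta_{-1},\tilde\theta_0,\tilde\theta_1 .
$$
By Lemma~\ref{l.return}, at a cost $\Lambda r$ we may discard the paths for which two entries are within $100r$ of each other.

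\smallskip
\emph{Types.} Let $\delta_j$ be the minimum of $s_0$ and the distances between entries with times at most $-n_j$. Then $100r\le\delta_0\le\dots\le\delta_p=s_0$, so $\delta_{j+1}\le r^{-1/p}\delta_j$ for some $j$. Each of the $n_j+1$ entries after time $-n_j$ is closer than $\delta_j/2$ to at most one entry with time at most $-n_j$. Counting inside $(-n_{j+1},-n_j]$, we find a time $\iota$ with $\iota+2L<0$ such that, for $d\approx\delta_j/2$:
\begin{enumerate}
\item the entries with times in $[\iota,\iota+2L]$ are at distance at least $d$ from all other entries;
\item before time $\iota$ the path is regular, and it has a $4r^{-1/p}d$-return there unless $4r^{-1/p}d\ge s_0$.
\end{enumerate}
Select one such pair $(\iota,d)$ by a fixed rule that depends only on the list, and call it the \emph{type} of the path. There are at most $\Lambda$ types. Fix one, and let $\one$ be its indicator. Let $\cH$ be the event (2). By Lemma~\ref{l.return},
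\begin{equation}\label{e.history}
\P(\cH)\le\Lambda d .
\end{equation}

\smallskip
\emph{Two paths.} By \eqref{e.noise}, replacing $w(x_0)$ by $w(x_\iota)$ costs $O(nr^2)$. Form a second path, whose data are marked with a star, by resampling only $\eta_\iota$ and $\eta_{\iota+1}$. These seeds do not affect $w(x_\iota)$ or $\cH$. So
\begin{equation}\label{e.CS}
\big|\E[w(x_\iota)\psi\one]\big|^2\le\P(\cH)\;\E[\psi\one\,\psi^*\one^*].
\end{equation}

Suppose $\psi$ is balanced at $\tilde\theta_i$, and $\tilde\theta_i$ is at distance more than $50r$ from the whole second list. By (G1), the fine coefficients near $\tilde\theta_i$ affect neither the two lists nor $\psi^*$. Integrating over them, we see that such pairs of paths contribute $O(r^{10})$.

For the remaining pairs, $(\theta_0,\theta_1)$ lies in a set $E$ determined by the second path. Its area is at most $\Lambda r$ if $\psi$ is balanced at one direction, and at most $\Lambda r^2$ if it is balanced at both.

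\begin{subl}
There is $\tau\ge d/\Lambda$ such that, apart from a set of measure $O(r^{10})$, whenever both paths have type $(\iota,d)$ there are consecutive times $k,k+1\in[\iota+2,\iota+2L-2]$ at which $\tau\le|\theta_i-\theta_i^*|\le d/10$.
\end{subl}

\begin{proof}
Let $M=\ell^{0.6}$ and $G=C_2^M$, with $C_2$ a large constant. Take $s\approx d/G^2$ and $\tau=s/G^3$.

Given $u$ and the first path, $x^*_{\iota+2}$ is within $O(v)$ of $x_{\iota+2}$ and has density at most $v^{-3}$. By Lemma~\ref{l.separation}, the pairs that stay within $c_0s$ for $L$ more steps have measure $O(v^{-3}e^{-c\ell^4})$. Discard them.

During the $M$ steps after the distance first exceeds $c_0s$, it remains between $cs/G$ and $CsG$. Call a time $i$ in that stretch \emph{bad} if $|\theta_i-\theta_i^*|<\tau$. If $i$ is bad, then $|\theta_{i-1}-\theta^*_{i-1}|\ge cs/G$ by (G2). Using (1), we see that the following event holds:
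\begin{itemize}
\item[$\cB_i$:] $|\theta_i-\theta_i^*|<\tau$, and $\theta_{i-1}$ is at distance at least $cs/G$ from all other directions of both paths up to time $i-1$.
\end{itemize}
In particular bad times are not consecutive. A tilt at step $i-1$ preserves $\cB_j$ for $j\le i-2$. So Lemma~\ref{l.one}, applied starting from the latest time, shows that each prescribed bad time costs a factor $\ell^C/G^2$.

If the conclusion fails, there are at least $M/3$ bad times. Summing over their positions gives measure at most $(\ell^C/G^2)^{M/3}\le2^{-cM^2}\le r^{10}$.
\end{proof}

By (1) for both paths, $\theta_k$ and $\theta_{k+1}$ are at distance at least $\tau$ from all other directions. Apply Lemma~\ref{l.two} with $\cB=\cH$, and sum over $k$:
$$
\E[\psi\one\,\psi^*\one^*]\le\Lambda\,|E|\,d^{-2}\,\P(\cH)+O(r^{10}),
$$
where $|E|$ is the above bound for the area of $E$. By \eqref{e.history}, the right side of \eqref{e.CS} is at most $\Lambda|E|$. This proves Lemma~\ref{l.balanced}.
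\end{proof}

\subsection{Proof of Proposition~\ref{p.function}}

Let $\sigma=r^{1/100}$. All test functions below are supported in a fixed compact exterior set, and may depend on the coarse layers. Let $g_i$ be the fine part of $u$ plus $\eta_i$. Then $g_i=O(r^2)$, $g_i'=o(r)$ and $g_i''=O(1)$. By (G2)--(G4),
\begin{gather}
x_{i+1}=Fx_i+2g_i'(\theta_i)\nu'(\theta_i)+O(r^2),\label{e.step}\\
\theta_1=\hat\theta+O(r^2),\qquad\text{where }\hat\theta=\tilde\theta_1+\beta\,g_0'(\tilde\theta_0).\notag
\end{gather}
Here $\beta\asymp1$ depends only on $x_0$ and the coarse layers.

One slope coefficient of scale $r$ enters $\hat\theta$ linearly, with factor $\beta ar$. By \eqref{e.smoothing}, $q(\hat\theta)$ and $q^2(\hat\theta)-\bar q$ are balanced at $\tilde\theta_0$. Because of the signs in the ripple, $q(\hat\theta)$ is also balanced at $\tilde\theta_1$.

We claim that if $Y=O(1)$ has Lipschitz constant $O(1/\sigma)$, then
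\begin{equation}\label{e.claim}
\big|\E[w(x_1)Y(x_1)q(\theta_1)]\big|\le\Lambda r .
\end{equation}
Indeed, we may replace $w(x_1)$ by $w(x_0)$ and $\theta_1$ by $\hat\theta$, at a cost $O(\ell^Cr)$. The function $Y(Fx_0)q(\hat\theta)$ is balanced at both directions. The remainder $(Y(x_1)-Y(Fx_0))q(\hat\theta)$ has size $O(r/\sigma)$ and is balanced at $\tilde\theta_1$. So \eqref{e.claim} follows from Lemma~\ref{l.balanced}.

Now suppose that $|D^kY|\lesssim\sigma^{-k}$ for $k\le2$. Let $Z^\pm$ be the Lipschitz vector fields $2\nu'(\theta^\pm(x))$, computed for the coarse oval. By \eqref{e.step},
$$
Y(x_2)=Y(Fx_1)+g_1'(\theta_1)\,(Z^-Y)(Fx_1)+O(r^2/\sigma^2).
$$
Multiply by $w(x_1)q(\theta_1)$ and integrate. The left side gives $O(\Lambda r)$, by \eqref{e.noise} and the time reversal of \eqref{e.claim}. The first term on the right gives $O(\Lambda r)$, by \eqref{e.claim}. In the second term write
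$$
g_1'q=\mu\bar q+\mu(q^2-\bar q)+(g_1'-\mu q)q .
$$
Evaluated at $\hat\theta$, the last two summands have size $O(r)$ and are balanced at $\tilde\theta_0$ and at $\tilde\theta_1$, respectively. After replacing $w(x_1)$ by $w(x_0)$ and $Fx_1$ by $F^2x_0$, Lemma~\ref{l.balanced} shows that they contribute $O(\Lambda r^{3/2}/\sigma)$. Therefore
$$
\mu\bar q\;\E\int w\cdot(Z^-Y)\circ F\,dm=O(\Lambda r).
$$
Since $\mu\ge r\ell^{-C}$, this and \eqref{e.noise} give $|\E\int w\,Z^-Y\,dm|\le\Lambda$. The same holds for $Z^+$.

Each coordinate vector field is a combination of $Z^+$ and $Z^-$ with Lipschitz coefficients. Mollify these coefficients at scale $\sigma$ and absorb them into $Y$, with an error $O(1)$. We obtain
\begin{equation}\label{e.BV}
\Big|\E\int w\,\partial_jY\,dm\Big|\le\Lambda,\qquad j=1,2.
\end{equation}

Let $z$ be the mollification at scale $\sigma$ of the conditional expectation of $w$ given the coarse layers. Then $\E\int z\phi=\E\int w\phi+O(\sigma)$. Taking for $Y$ in \eqref{e.BV} the mollification of $\one_K\sign\partial_jz$, we get the gradient bound.

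Finally, let $f=z\circ F-z$. For a test function $Y=O(1)$ with Lipschitz constant $O(\sigma^{-1/2})$, relations \eqref{e.noise} and \eqref{e.step} give $|\E\int fY|\lesssim\sqrt\sigma$. So the mollification of $f$ at scale $\sqrt\sigma$ has expected $L^1(K)$ norm $O(\sqrt\sigma)$. By the gradient bound, it differs from $f$ by at most $\Lambda\sqrt\sigma$ in the same norm. Replacing $F$ by $T_u$ costs $O(r/\sigma)$. \qed

\section{Absence of Barriers}\label{s.barrier}

In this section there are no seeds. We write $T=T_u$ and $\theta_j(x)=\theta^+(T^jx)$, and we set
$$
D_0=2^{\ell^{0.87}},\qquad j_0=\ell^{0.9},\qquad j_1=\ell^{0.92},\qquad J=\ell^{0.97}.
$$
All arcs are piecewise smooth.

\subsection{Caged Arcs}

A \emph{cage} is a sequence of intervals $I_j\subset\T$, $-\tau^-\le j\le\tau^+$, where $1\le\tau^\pm\le J$. We require that they have length at most $\rho$ and endpoints in $r\Z$, and that $I_j\cap I_0=\varnothing$ for $j\neq0$. Let
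$$
S^\pm=\{x;\ \theta_{\pm j}(x)\in I_{\pm j}\text{ for }0\le j\le\tau^\pm\}.
$$
Let $\gamma\subset K$ be an arc, and let $e$ be the length of $\theta_0(\gamma)$. We say that $\gamma$ is \emph{caged} if $e\ge r^{1/4}$ and there is a cage such that:
\begin{itemize}
\item each $I_j$ contains the $\sqrt r$-neighborhood of $\theta_j(\gamma)$;
\item $m(S^\pm)\le\ell^{-50}e^2$.
\end{itemize}

\begin{lemma}\label{l.cage}
With probability $1-o(1)$, there are no caged arcs.
\end{lemma}

\begin{proof}
We may assume that $\theta_0$ takes its extreme values on $\gamma$ at the endpoints. Let $R\approx\ell^{-21}e$. In the middle third of $\theta_0(\gamma)$, choose a progression of $\ell^3$ centers of the layer of scale $R$, with spacing $10R$. The \emph{data} of $\gamma$ are the cage, $R$, the progression, and the squares of an $r$-grid that contain the endpoints of $\gamma$. There are $2^{O(\ell J)}\le2^{\ell^2}$ possible data.

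Fix the data, and fix all coefficients except the vector $\xi$ of slope coefficients at the chosen centers. Suppose that two values $\xi$, $\bar\xi$ admit caged arcs $\gamma$, $\bar\gamma$ with these data. We will show that $|\xi_c-\bar\xi_c|=o(1)$ for each chosen center $c$. The data then have probability at most $2^{-\ell^3}$, which proves the lemma.

Write $T_\xi$ for the map. By (G1), the sets $S^-$ and $T_\xi S^+$ do not depend on $\xi$. Join corresponding endpoints of $\gamma$ and $\bar\gamma$ by segments, to form a closed curve. Since $C^Jr<\sqrt r$, this curve lies in $S^-$. For $0\le j<\tau^-$, its $j$-th preimage lies in the topological disc $\{\theta^-\in I_{-j-1},\ \theta^+\in I_{-j}\}$. Homeomorphisms preserve winding numbers mod $2$. So \emph{every point around which the curve winds an odd number of times belongs to $S^-$.} The same argument applies to $T_\xi\gamma$, $T_{\bar\xi}\bar\gamma$ and the set $T_\xi S^+$.

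Use the coordinates $(\theta,t)$ of the oval with $\xi=0$, and let $\Psi_\xi=T_0^{-1}T_\xi$. This homeomorphism preserves area, and it is the identity outside the strips $|\theta-c|\le2R$. By (G3), on $|\theta-c|\le R$,
$$
\Psi_\xi(\theta,t)=(\theta,\ t+2aR\xi_c)+O(R^2).
$$

Fix $c$. All our arcs lie in a band $|t-t_0|\le C\rho$. For a point of the strip, let $N_\gamma\in\{0,1\}$ be the parity of the number of crossings of $\gamma$ above that point. Then $N_\gamma=1$ below the band, $N_\gamma=0$ above it, and $N_{\Psi_\xi\gamma}=N_\gamma\circ\Psi_\xi^{-1}$. By the statement in italics and its forward analogue,
\begin{equation}\label{e.parity}
\|N_\gamma-N_{\bar\gamma}\|_{L^1}+\|N_{\Psi_\xi\gamma}-N_{\Psi_{\bar\xi}\bar\gamma}\|_{L^1}\le m(S^-)+m(S^+)\lesssim\ell^{-8}R^2 .
\end{equation}

Let $f(\theta,t)$ be the product of the tent function $(1-|\theta-c|/R)_+$ with a cutoff in $t$ at scale $\rho$, equal to $1$ on twice the band. Translation in $t$ changes $f$ only where $N_\gamma$ is known. Hence
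$$
\int(N_{\Psi_\xi\gamma}-N_\gamma)f\,dm=\int N_\gamma\,(f\circ\Psi_\xi-f)\,dm=c_*aR^2\xi_c+O(\rho R^2),
$$
where $c_*\asymp1$ does not depend on $\xi$ or $\gamma$. Subtract the same identity for $\bar\xi$ and use \eqref{e.parity}. Since $a=\ell^{-6}$, we get $|\xi_c-\bar\xi_c|\lesssim\ell^{-2}$.
\end{proof}

\subsection{Slow Arcs}

Fix constants $c_1\ll c_2\ll c_0$. An arc $\gamma\subset K$ is \emph{slow} if
$$
\diam\gamma\ge\rho/D_0\qquad\text{and}\qquad \diam T^j\gamma\le c_1\rho\quad\text{for }|j|\le2J .
$$

\begin{lemma}\label{l.slow}
With probability $1-o(1)$, the union of the slow arcs can be covered by discs of radii at least $\rho$ whose sum of radii is $o(1)$.
\end{lemma}

\begin{proof}
Let $\rho'=2\ell^{100}\rho$. Call a point \emph{$n$-clean} if its orbit has no $\rho'$-return in $[0,n]$ and none in $[-n,0]$.

\smallskip
\emph{Moving to a clean point.} Consider the points with two $\rho'$-returns in $[-2j_1,2j_1]$ whose index sums differ. On the $\rho$-disc around such a point, both pairs are $C^{j_1}\rho'$-returns. By Lemma~\ref{l.double}, the union of these discs has expected area at most $\ell^{Cj_1}\rho^2$. So these points can be covered by $\rho$-discs whose expected sum of radii is at most $\ell^{Cj_1}\rho=o(1)$.

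Let $x$ be any other point. If it is not $j_0$-clean, take a return $i<j$ that shows this, and let $k=\lfloor(i+j)/2\rfloor$. Consecutive indices cannot form a return. So a return lying on one side of $k$ has sum different from $i+j$, and therefore $T^kx$ is $j_1$-clean.

It is thus enough to prove the following, with $K$ enlarged, for $(n,D)=(j_0,D_0)$ and for $(n,D)=(j_1,C^{j_0}D_0)$:
\begin{quote}
With probability $1-o(1)$, the $n$-clean points that lie on an arc $\gamma$ with $\diam\gamma\ge\rho/D$ and $\diam T^j\gamma\le c_1\rho$ for $|j|\le J$ can be covered by $\rho$-discs whose sum of radii is at most $e^{-cn}$.
\end{quote}
Indeed, pulling back by the maps $T^k$, $|k|\le j_0$, multiplies this sum by $C^{j_0}=e^{o(j_1)}$. In both cases $\log D=o(n)$.

\smallskip
\emph{Fat points are rare.} Let $x$ be $n$-clean. Let $I_j$ be an interval with endpoints in $r\Z$, of length about $c_2\rho$ and nearly centered at $\theta_j(x)$. Let $\tau>n$ be the first time at which $[0,\tau]$ contains a $\rho'$-return of $x$, or $\tau=J$ if that is smaller. Put
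$$
S(x)=\{y;\ \theta_j(y)\in I_j\text{ for }1\le j<\tau\}.
$$
Call $x$ \emph{fat} if $m(S(x))>\rho^2/D^9$.

By (G2), the orbit of each $y\in S(x)$ is within $c_0\rho/2$ of that of $x$ at times $0,\dots,\tau$. In the notation of Lemma~\ref{l.separation}, with $s=\rho$, we thus have $S(x)\subset S_\tau(y)$. Moreover $y$ satisfies $\cA_\tau(2\rho')$ if $\tau<J$, and $\cA_J(\pi)$ otherwise.

Recall that $A_\rho$ is a constant. By Lemmas~\ref{l.separation} and~\ref{l.return}, the union of the sets $S(x)$ over fat $x$ has expected area at most
$$
CD^9\Big(\sum_{\tau>n}e^{-c\tau}\Lambda\rho+e^{-cJ}\Big)\le D^9\Lambda\rho\,e^{-cn}.
$$
Points that are $\rho$-separated have disjoint sets $S(x)$. So the fat points are covered by $\rho$-discs whose expected sum of radii is at most $D^{18}\Lambda e^{-cn}\le e^{-cn/2}$. The same holds in reversed time.

\smallskip
\emph{Other points give caged arcs.} Suppose $x\in\gamma$ is $n$-clean, and is fat in neither time direction. If $\theta_0(\gamma)$ has length at least $\rho/D^4$, then the intervals $I_j$, taken strictly between the two stopping times, show that $\gamma$ is caged.

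Otherwise $\theta_1(\gamma)$ has length at least $c\rho/D$, by (G2). Shrink $I_0$ to length $O(\rho/D^4)$ around $\theta_0(\gamma)$, and use $I_0,I_1,\dots,I_{\tau-1}$ as a cage centered at $I_1$. Its sets have areas $m(S^-)\lesssim\rho^2/D^4$ and $m(S^+)\le\rho^2/D^9$. So $T\gamma$ is caged.

Both possibilities are excluded by Lemma~\ref{l.cage}.
\end{proof}

\subsection{Almost Invariant Functions}

\begin{prop}\label{p.barrier}
Let $Q$ be a closed exterior square with sides parallel to the axes. Let $\phi$ be a smooth function of zero mean supported in $Q$, and let $\delta>0$. There is a compact exterior set $K'$ such that the following holds with probability $1-o(1)$. Every smooth $z$ with $|z|\le1$ and
$$
\int_{K'}|\nabla z|\,dm\le2^{\ell^{0.86}},\qquad\int_{K'}|z\circ T-z|\,dm\le r^{1/300}
$$
satisfies $|\int z\phi\,dm|<\delta$.
\end{prop}

\begin{proof}
Let $K$ be a compact neighborhood of $Q$, and take $K'$ from Lemma~\ref{l.kam}. Fix $u$ satisfying Lemma~\ref{l.slow}. Suppose that $z$ satisfies the hypotheses and $|\int z\phi|\ge\delta$. Then there are $b_0\in\R$ and $\delta'>0$, the latter independent of $\ell$, such that both $Q\cap\{z\le b_0-2\delta'\}$ and $Q\cap\{z\ge b_0+2\delta'\}$ have area at least $\delta'$.

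Choose $b$ uniformly in $[b_0-\delta',b_0+\delta']$. For $|j|\le2J$, let $\Gamma_j$ be independent uniform translates of the square grid of mesh $c_1\rho/2$. Color a point $x\in K\cap T^{-j}\Gamma_j$ \emph{black} if $z(T^jx)<b$, and \emph{white} if $z(T^jx)>b$. Call it a \emph{mark} if $z(T^jx)=b$.

By the coarea formula, the expected number of marks is $O(J2^{\ell^{0.86}}/\rho)$. By the area formula, the expected number of points of $K$ that lie on two pulled-back grids and receive different colors from them is at most
$$
C^J\rho^{-2}\sum_{i,j}\int_K|z\circ T^i-z\circ T^j|\,dm\le C^J\rho^{-2}r^{1/300}=o(1).
$$
So we can fix $b$ and the grids such that the colors are consistent, there are $O(J2^{\ell^{0.86}}/\rho)$ marks, all crossings in $K$ are transverse, and no mark is a crossing or a vertex.

The set $\Gamma=\bigcup_jT^{-j}\Gamma_j$ is connected. So its complementary components, the \emph{faces}, have connected boundaries. Let $U$ be the union of the closed faces that meet $Q$ and contain a mark. Any other face meeting $Q$ has a boundary of a single color, and we give it that color. The color is then locally constant on $Q\smallsetminus U$.

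Each mark borders at most two faces. So the faces in $U$ of diameter less than $3\rho/D_0$ have total diameter $O(J2^{\ell^{0.86}}/D_0)=o(1)$. Every point of a larger face lies on a slow arc inside that face. By Lemma~\ref{l.slow}, both coordinate projections of $U$ have length $o(1)$.

The horizontal and vertical segments that cross $Q$ and miss $U$ have connected union. So they all have one color, say black. In particular, $z<b$ on all but a proportion $o(1)$ of the horizontal lines of $\Gamma_0$ in $Q$.

Let $f=(z-b)_+$. Its average over those lines is $o(1)$. This average differs from the average over $Q$ by $O(\rho+\rho\int_K|\nabla z|)=o(1)$. But $\int_Qf\,dm\ge\delta'^2$, a contradiction.
\end{proof}

\section{Proof of the Main Result}\label{s.proof}

\begin{proof}[Proof of Theorem~\ref{t.main}]
Let $Q$ be a closed square with rational vertices and sides parallel to the axes. Let $\cO_Q\subset\cO$ be the open set of ovals that have $Q$ in their exterior. Let $\phi$ be a smooth function of zero mean supported in $Q$, and let $\delta_0>0$.

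\smallskip
\emph{The set $\{h\in\cO_Q;\ \Delta(h,\phi)\ge\delta_0\}$ is nowhere dense.} Each finite ergodic average of $\phi$ depends continuously on $h$ in $L^1(m)$. So $\Delta(\cdot,\phi)$ is upper semicontinuous, and the set is closed in $\cO_Q$. If it had an interior point, it would contain a $C^2$ ball around a smooth oval $h_0$.

Use this ball in the previous sections, and let $z$ be given by Proposition~\ref{p.function}. By Markov's inequality, $z$ satisfies the hypotheses of Proposition~\ref{p.barrier} with probability $1-o(1)$. Taking $\delta=\delta_0/2$ there, we obtain
$$
\delta_0-o(1)\le\E\int z\phi\,dm\le\delta_0/2+o(1),
$$
which is false for large $\ell$.

\smallskip
\emph{Ergodicity.} For each $Q$, choose a countable family of such functions $\phi$ that is dense among the functions of zero mean in $L^1(Q)$. By Baire's theorem there is a residual set of $h\in\cO$ such that $\Delta(h,\phi)=0$ for every exterior square $Q$ and every $\phi$ in its family.

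Fix such an $h$, and let $f$ be a bounded $T_h$-invariant function. Then $|\int f\phi\,dm|\le\|f\|_\infty\,\Delta(h,\phi)=0$. So $f$ is almost everywhere constant on each exterior square. Since the exterior is connected, $f$ is almost everywhere constant on it.

\smallskip
\emph{Conservativity.} A wandering set of positive area could be split into two sets of positive area. Their full orbits would be disjoint invariant sets, contradicting ergodicity.
\end{proof}

\end{document}
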